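\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\imag}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Touching waves and closed loops in the global bifurcation of capillary-gravity waves with constant vorticity}
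\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady periodic water waves of finite depth and constant vorticity under gravity and surface tension. The known global bifurcation theorems for these waves allow a branch to become unbounded or singular. We show that neither can happen before the free surface touches itself. For all values of the parameters, each global curve issuing from a laminar flow either reaches an overhanging wave with a regular, self-touching profile, or is a closed loop. The first alternative holds for all but finitely many of the curves, and the second does occur. When the vorticity is zero or weak, every bifurcating continuum contains a touching wave. The proofs rest on a priori bounds for all waves with embedded profile, and on the conservation of the number of inflection points at high speed.
\end{abstract}

\section{Introduction}

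The explicit capillary waves of Crapper \cite{Cr} form a family which starts at a flat surface, overturns, and ends with a profile that touches itself and traps a bubble of air. Kinnersley \cite{Ki} found their analogues in finite depth. Once gravity or vorticity is added such formulae are lost, and one would like to know how much of this picture survives.

Global continua of rotational capillary-gravity waves whose profiles are graphs were constructed by Walsh \cite{Wa}. Starting from the conformal formulation of \cite{CV,M}, de Boeck \cite{dB} removed the restriction on the profile when the vorticity is constant. Each of his curves is a closed loop, or else along it the mass flux or the $C^{2,\al}$ norm of the profile is unbounded, or the conformal map degenerates. The surface is also allowed to cross itself or the bed. Wahl\'en and Weber \cite{WW} extended the construction of continua to general vorticity and refined the alternatives, among which unboundedness remains. Similarly, the interfacial waves of Ambrose, Strauss and Wright \cite{ASW} may become arbitrarily fast, long or curved. For the related problem of rotating drops \cite{MW}, Zhang, Zhang and Zhu \cite{ZZZ} recently bounded the speed along a curve, assuming a H\"older bound on the logarithm of the conformal factor. They also found loops near a double root of the dispersion relation (a situation which does not arise here) and excluded compact continua in the irrotational case.

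Overhanging or touching waves under gravity have been obtained by perturbing explicit solutions \cite{AAW,CEG,dB2,HW}. Without surface tension, Cadiot and Haziot \cite{CH} have followed a branch to self-contact, at particular parameter values, by a computer-assisted proof.

In this paper we eliminate all the unbounded and singular alternatives of \cite{dB} up to the first self-contact, with no assumption on the solutions and for arbitrary positive gravity, surface tension, depth and wavelength and arbitrary constant vorticity. Every curve therefore reaches a touching wave or is a closed loop. Only finitely many of the curves fail to reach a touching wave, and an irrotational example shows that such a failure is possible. For zero or weak vorticity, every \emph{continuum} nevertheless contains a touching wave.

The main difficulty is to prevent the curvature from concentrating. We show that concentration would produce the flow around the tip of a slit, whose suction cannot be balanced by surface tension and gravity. Several of the tools are borrowed. Flow force functions are used, for instance, in \cite{KLW}. The monotonicity formula is of the kind found in \cite{ACF,Bo}, and the two-point function in Lemma \ref{disc} is that of Andrews \cite{An}. The identity behind our count of inflection points adapts one used by Toland \cite{T} for the Peierls--Nabarro equation. The loop arises from a mode interaction of the type studied in \cite{TJ}, in the shallow-water regime of \cite{Zu}.

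In \S2 we formulate the problem, and in \S3 we prove the a priori bounds. The main result, Theorem \ref{main}, is stated and proved in \S4.

\section{The free boundary problem}

Fix $g,\si,h,k>0$, $\gamma\in\R$ and $\al\in(0,1)$. We seek a $2\pi/k$-periodic domain $\Omega$ of conformal mean depth $h$ in the $(X,Y)$-plane, lying between the bed $\cB=\{Y=-h\}$ and a simple $C^{2,\al}$ curve $\cS$, and a periodic stream function $\psi$ with
\begin{equation}\label{fbp}
\begin{gathered}
\Delta\psi=-\gamma\ \text{ in }\Omega,\qquad \psi=-m\ \text{ on }\cB,\qquad \psi=0\ \text{ on }\cS,\\
|\nabla\psi|^2+2gY-2\si\kappa=Q\ \text{ on }\cS.
\end{gathered}
\end{equation}
Here $\cS$ is oriented with the water on its right, $\kappa$ is its signed curvature, $m$ is the relative mass flux and $Q$ is a constant. Replacing $(h,m,\gamma,g,\si)$ by $(kh,km,\gamma/k,g/k,k\si)$, we assume from now on that $k=1$.

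\subsection{The conformal formulation}

Let $\cR=\{\zeta=x+iy:-h<y<0\}$, and write $[f]$ for the mean of a $2\pi$-periodic function. The Hilbert transform $\cC$ for the strip sends $\cos nt$ to $\coth(nh)\sin nt$ and $\sin nt$ to $-\coth(nh)\cos nt$. We recall some of its properties from \cite{CSV,CV}. It is bounded on H\"older spaces and on $L^p$, $1<p<\infty$, and it is a principal value convolution with a kernel of size $O(1/|r|)$. If $G$ is periodic and holomorphic in $\cR$, H\"older continuous on $\overline\cR$ and real on $y=-h$, then its mean is the same on every horizontal line, and
\begin{equation}\label{conj}
[\imag G]=0,\qquad \re G=[G]+\cC(\imag G)\qquad\text{on }y=0.
\end{equation}
Also, for periodic $f\in C^{1,\al}$,
\begin{equation}\label{kernel}
\cC f'(t)=\mathrm{p.v.}\!\int_{-\pi}^{\pi}K(r)\big(f(t)-f(t-r)\big)\dd r,\qquad
K(r)=\frac1{2\pi h}+\frac{\pi}{4h^2}\sum_{j\in\mathbb Z}\sinh^{-2}\frac{\pi(r-2\pi j)}{2h}.
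\end{equation}
Note that $K(r)$ is positive and comparable to $r^{-2}$ for $0<|r|\le\pi$.

Let $w$ belong to the space $C^{2,\al}_{2\pi,0}$ of $2\pi$-periodic $C^{2,\al}$ functions of zero mean. Let $z=X+iY$ be the holomorphic function on $\cR$ with $z-\zeta$ periodic, $Y=-h$ on $y=-h$, and $z(t)=t+\cC w(t)+iw(t)$ for $t\in\R$. On the real axis put $\cW=|z'|^2$, $\kappa=\imag(z''/z')/|z'|$ and
\begin{equation}\label{Pdef}
P=\la+\gamma\Big(\frac{[w^2]}{2h}+\cC(ww')-w-w\,\cC w'\Big),\qquad \la=\frac mh-\frac{\gamma h}2 .
\end{equation}
By \cite{CV,M} (see \cite[\S2.1]{dB}), problem \eqref{fbp} is equivalent to
\begin{gather}
P^2/\cW+2gw-2\si\kappa=Q,\label{bern}\\
\cW>0,\qquad w>-h,\qquad z\text{ is injective on }\R.\label{phys}
\end{gather}
In that case $z:\overline\cR\to\overline\Omega$ is a diffeomorphism and $P=\p_y(\psi\circ z)|_{y=0}$, so the zeros of $P$ are the stagnation points on $\cS$. When $z'$ has no zero in $\overline\cR$, \cite[Theorem 2.1]{dB} shows that \eqref{bern} is equivalent to
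\begin{equation}\label{dBeq}
w''=w'\cC\hat w+(1+\cC w')\hat w,\qquad 2\si\hat w=P^2\cW^{-1/2}-(Q-2gw)\cW^{1/2},
\end{equation}
where $Q=Q(m,w)$ is fixed by $[\hat w]=0$.

We call a solution $(m,w)$ \emph{physical} if it satisfies \eqref{phys}, which is an open condition. The set of physical solutions is denoted by $\cP\subset\R\times C^{2,\al}_{2\pi,0}$. A \emph{touching wave} is a solution for which $w>-h$, $z'\ne0$ on $\overline\cR$, and $z$ is injective on $\cR$ but not on $\R$. At a double point of such a profile the two arcs are tangent, with the water on opposite sides, since otherwise $z$ would not be injective on $\cR$. A touching wave overhangs, that is, $1+\cC w'<0$ somewhere, because a regular curve along which $X$ is non-decreasing is simple. All nearby waves then overhang too.

For physical and touching waves we write $\log z'=F=\tau+i\theta$, with $F$ periodic and real on $y=-h$. On the real axis $\kappa=e^{-\tau}\theta'$.

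\subsection{The balance of momentum}

Let $(m,w)\in\cP$. Let $\mathcal A$ be the area of one period of $\Omega$, let $\cS_0$ be one period of $\cS$, and let $s$ denote arclength. Put
$$q=|\nabla\psi|,\qquad b=Q-2gY,\qquad H=\max w\ge0,\qquad \La=1+Q .$$
Then
\begin{equation}\label{basic}
2\si\kappa=q^2-b\ \text{ on }\cS,\qquad \int_{\cS_0}q^2\,\dd s=\int_{\cS_0}b\,\dd s,\qquad Q\ge2gH.
\end{equation}
The second relation holds because $\theta$ is periodic, and the third because $\kappa\le0$ at a highest point. In particular $0\le b\le Q+2gh$ in $\Omega$.

\begin{lem}\label{form}
Let $V=\psi_Y+i\psi_X$ and $\omega=V^2\,\dd z-(b-2\gamma\psi)\,\dd\bar z$. Then
$$\dd\omega=-2g\,\dd X\wedge\dd Y\ \text{ in }\Omega,\qquad \omega=2i\si\,\dd(e^{-i\theta})\ \text{ along }\cS,$$
and
\begin{equation}\label{vert}
\frac1{2\pi}\int_0^{2\pi}\psi_Y(X,-h)^2\,\dd X=Q+2gh+2\gamma m-\frac g\pi\mathcal A .
\end{equation}
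Moreover, there is a periodic function $\Phi$, constant on $\cB$ and equal to $2\si\cos\theta$ on $\cS$, such that
\begin{equation}\label{Phi}
\Phi_Y+i\Phi_X=V^2+b-2\gamma\psi,\qquad -\Delta\Phi=2g+4\gamma\psi_Y .
\end{equation}
\end{lem}

\begin{proof}
Since $V=2i\psi_z$, we have $\p_{\bar z}V^2=2\gamma\psi_z$. Thus $V^2\dd z+2\gamma\psi\,\dd\bar z$ is closed, which gives $\dd\omega$. On $\cS$ we have $V=\pm qe^{-i\theta}$, so $\omega=(q^2-b)e^{-i\theta}\dd s=2\si e^{-i\theta}\dd\theta$. On $\cB$ we have $\omega=(\psi_Y^2-Q-2gh-2\gamma m)\dd X$. Stokes' theorem on one period now gives \eqref{vert}. The form $\imag\omega$ is closed, and we take $\Phi$ to be a suitable primitive of it. The second equation in \eqref{Phi} follows on applying $\p_{\bar z}$ to the first.
\end{proof}

\section{A priori bounds}

In this section $(m,w)\in\cP$ is arbitrary, and need not be even. Positive constants $c,C$, and those implicit in $\asymp$, depend only on $g,\si,h$ and an upper bound for $|\gamma|$. We regard $y$ as a harmonic function on $\Omega$, so that $|\nabla y|=1/|z'|$. We write $d$ for the distance to $\cS$, and $\nu=-ie^{i\theta}$ for the unit normal pointing into the water. If $\chi$ is the periodic solution of $\Delta\chi=-1$ in $\Omega$ with $\chi=0$ on $\p\Omega$, then
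\begin{equation}\label{split}
\psi=my/h+\gamma\chi .
\end{equation}

\subsection{Preliminary estimates}

\begin{lem}\label{koebe}
On $\cB$ we have $d\asymp1$ and $|\nabla y|\asymp1$. On $\Omega\cup\cB$,
$$|\nabla y|\asymp |y|/d,\qquad cy^2\le d\le C,\qquad |y|(Y+h)^2\le C,\qquad 0\le\chi\le Cd^{1/2},\qquad|\nabla\chi|\le Cd^{-1/2}.$$
\end{lem}

\begin{proof}
By reflection, $z$ is univalent for $-2h<y<0$, and we apply Koebe's theorems \cite[\S1.3]{Po}. They give $d\asymp|y||z'|$. On $y=-h$ the function $z'$ is positive with mean $1$, and $|z''/z'|\le4/h$, so $z'\asymp1$ there. The distortion theorem in the disc of radius $h$ about $x-ih$ gives $|z'|\ge c|y|$, so $d\ge cy^2$. The periodic curve $\cS$ attains every height between $\min w\le0$ and $H$, so $d\le\pi+h$. Hence $|z'|\le C/|y|$ and $Y+h\le C\log(h/|y|)$.

Let $p\in\Omega$ be at distance $\delta\le d(p)$ from $\p\Omega$, and let $f$ map the unit disc $\mathbb D$ conformally onto $\Omega$ with $f(0)=p$. For $|\xi|=r$, the same theorems give $|f'(\xi)|\le C\min\{\delta(1-r)^{-3},(1-r)^{-1}\}$. By integration, $|f(\xi)-p|\le Cr\log(1+\delta(1-r)^{-2})$. Integrating Green's function by means of its level sets, we obtain
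$$\chi(p)=\frac1{2\pi}\int_0^1|f(r\mathbb D)|\,\frac{\dd r}r\le C\int_0^\infty\log^2(1+\delta/r^2)\,\dd r\le C\delta^{1/2}.$$
The bound on $\nabla\chi$ follows from the gradient estimates in the interior and at the flat bed.
\end{proof}

\begin{lem}\label{barrier}
Suppose that $|\kappa|\le M$, where $M\ge1$, and let $p\in\cS$ and $0<r\le c/M$. The arc of $\cS$ through $p$ divides the disc $B_r(p)$ in two. Let $\Omega_r(p)$ be the intersection of $\Omega$ with the part into which $\nu$ points. If $f\in C^2(\overline\Omega)$ vanishes on $\cS$, then
$$|\nabla f(p)|\le C\Big(r^{-1}\sup_{\Omega_r(p)}|f|+r\sup|\Delta f|\Big).$$
\end{lem}

\begin{proof}
For small $c$, the disc misses the bed and the other part contains a disc of radius $r/4$ tangent to $\cS$ at $p$. Compare $\pm f$ with a radial barrier on the intersection of $\Omega_r(p)$ with the concentric annulus of radii $r/4$ and $r/2$. Other arcs of $\cS$ may bound this set, but $f$ vanishes on them.
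\end{proof}

\begin{lem}\label{holder}
We have $m^2\le C\La$ and $\La\le C(1+m^2+H)$. In $\Omega$,
\begin{equation}\label{psibd}
|\psi|\le C(1+|m|)d^{1/2},\qquad |\psi|\le C\Big(d^{1/2}+\frac{\La d}{1+|m|}\Big).
\end{equation}
\end{lem}

\begin{proof}
On the bed $\psi_Y=m/(hz')+O(1)$, and $0<\mathcal A\le2\pi(h+H)$. The first two claims therefore follow from \eqref{vert}. The first bound in \eqref{psibd} follows from \eqref{split} and Lemma \ref{koebe}, and it implies the second when $|m|\le1$.

Let $|m|\ge1$. Write
$$\Phi=ay-\frac{2\gamma m}h(Y+h)y+\Phi_0,$$
where the constant $a$ is chosen so that $\Phi_0=0$ on $\cB$. Then $|\Phi_0|\le2\si$ on $\cS$ and $-\Delta\Phi_0=2g+4\gamma^2\chi_Y$. For a large constant $C_1$ we have $-\Delta(C_1\chi-\chi^2)\ge1+|\nabla\chi|^2$. The maximum principle thus gives $|\Phi_0|\le C$, whence $|\nabla\Phi_0|\le C/d$ on $\Omega\cup\cB$. Evaluating the first equation of \eqref{Phi} on the bed, we find $|a|\le C\La$. By Lemma \ref{koebe},
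$$|m|(Y+h)|\nabla y|\le C|m||y|^{1/2}/d\le C(1+\La|y|)/d .$$
Hence \eqref{split} and \eqref{Phi} yield
$$\frac{m^2y^2}{d^2}\le C\Big(|V|^2+\frac1d\Big)\le C\Big(\La+\frac{\La|y|}d+\frac1d\Big).$$
Solving this quadratic inequality and using $\La^{1/2}\le C\La/|m|$, we get $|my|\le C(d^{1/2}+\La d/|m|)$, as required.
\end{proof}

\subsection{The velocity and the curvature}

\begin{prop}\label{curv}
We have $H\le C$ and $\La\asymp1+m^2$, and $q^2+|\kappa|\le C\La$ on $\cS$.
\end{prop}

\begin{proof}
Put $M=\max_\cS q^2$. If $Q\ge1$, then the part of $\cS_0$ where $b\ge Q/2$ has length at least $c(1+H)$. Indeed, it is either all of $\cS_0$, or it joins the heights $0$ and $Q/4g\ge H/2$. Also $\int_{\cS_0}q\,\dd s\le2\pi|m|/h+|\gamma|\mathcal A$, by \eqref{split} and the divergence theorem. So \eqref{basic} gives
\begin{equation}\label{circ}
\La(1+H)\le CM^{1/2}(1+|m|+H)\qquad\text{if }Q\ge1 .
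\end{equation}
It suffices to prove that $M\le C\La$. For then \eqref{circ} and $m^2\le C\La$ bound $H$ when $\La$ is large, while $H\le Q/2g$ bounds it otherwise. The other claims follow from Lemma \ref{holder} and \eqref{basic}.

Suppose, then, that $M_j/\La_j\to\infty$ along a sequence of physical solutions. We pass to subsequences without comment.

\emph{Step 1: blow-up.} If $|m_j|\to\infty$, then $\La_j/(|m_j|M_j^{1/2})\to0$. This follows from \eqref{circ} if $H_j\to\infty$, and from $\La_j=O(m_j^2)$ if $H_j$ is bounded. Thus, whether $m_j$ is bounded or not, \eqref{psibd} gives
\begin{equation}\label{crit}
|\psi_j|\le Ad^{1/2}+o(1)M_j^{1/2}d
\end{equation}
with $A$ independent of $j$. Extend $\psi_j$ by zero to the air, choose $p_j\in\cS_j$ with $q_j(p_j)^2=M_j$, and set
$$v_j(\xi)=M_j^{1/2}\psi_j(p_j+\xi/M_j).$$
In these coordinates the bed recedes to infinity, and $\Delta v_j\to0$ in the water. By \eqref{crit} and the interior gradient estimate, there is a constant $A'$ such that, on any fixed disc, the $C^{1/2}$ seminorm of $v_j$ is at most $A'$ for large $j$. Every circle about $p_j$ meets $\cS_j$.

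Let $\mathcal V$ be the class of functions on $\mathbb C$ which have $C^{1/2}$ seminorm at most $A'$, are harmonic where they are non-zero, and vanish at $0$ and somewhere on each circle centred at $0$. We have shown that $v_j\to v\in\mathcal V$ locally uniformly. Since $|\kappa_j|\le CM_j$, Lemma \ref{barrier} with $r\asymp1/M_j$ shows that $v\not\equiv0$.

\emph{Step 2: blow-down.} Every $f\in\mathcal V$ lies in $H^1_{\rm loc}$ and satisfies $\Delta f^2=2|\nabla f|^2$ in distributions. To see this, test $\Delta f=0$ with $\mathrm{sgn}(f)(|f|-\eps)_+$ times a cut-off and let $\eps\to0$. Consequently, locally uniform convergence in $\mathcal V$ implies convergence of $D_f(r)=\int_{B_r}|\nabla f|^2$, and $D_f(r)/r$ is bounded.

Let $f_r$ and $f_T$ be the radial and tangential derivatives. Since $f$ has a zero on $\p B_r$, Wirtinger's inequality gives $\|f\|\le2r\|f_T\|$ in $L^2(\p B_r)$. So for almost every $r$,
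\begin{equation}\label{mono}
D_f(r)=\int_{\p B_r}ff_r\le2r\|f_T\|\|f_r\|\le rD_f'(r).
\end{equation}
Hence $D_v(r)/r$ increases to a limit $\ell\in(0,\infty)$. Along a sequence $R\to\infty$, the functions $R^{-1/2}v(R\xi)$ converge to some $v_\infty\in\mathcal V$ with $D_{v_\infty}(r)=\ell r$. For $v_\infty$ there is equality throughout \eqref{mono}. This forces $\p_rv_\infty=v_\infty/2r$ and equality in Wirtinger's inequality, so that
$$v_\infty(\xi)=a\re(e^{-i\beta}\xi)^{1/2}$$
for some real $a\ne0$ and $\beta$, with the principal square root. By a diagonal argument there are $\rho_j>0$ with $\rho_j\La_j\to0$ such that $u_j(\xi)=\rho_j^{-1/2}\psi_j(p_j+\rho_j\xi)$ tends to $v_\infty$ locally uniformly. As $\Delta u_j^2=2|\nabla u_j|^2+o(1)$, we also have $\int_{B_r}|\nabla u_j|^2\to\ell r$ for each $r$.

\emph{Step 3: the force on the slit.} Fix $R>2$ and take $j$ large, depending on $R$. Below, $O(1)$ is bounded independently of $R$ and $j$. Since $|b-2\gamma\psi|\le C\La$, in the variable $\xi$ we have
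$$\omega=(2i\p_\xi u_j)^2\dd\xi+o(1)\,\dd\bar\xi .$$
Choose $r_l\in[R^l,2R^l]$, $l=0,1,2$, with $\int_{\p B_{r_l}}|\nabla u_j|^2\le3\ell$. The integral of $\omega$ over any arc of these circles lying in the water is $O(1)$. Because $v_\infty\ne0$ on the segment from $e^{i\beta}$ to $2R^2e^{i\beta}$, a neighbourhood of this segment lies in the water, and there $u_j\to v_\infty$ in $C^1$. So, for the segments $I_l$ from $r_{l-1}e^{i\beta}$ to $r_le^{i\beta}$,
$$\int_{I_l}\omega=-\tfrac14a^2e^{-i\beta}\log R+O(1),\qquad l=1,2 .$$

From $r_le^{i\beta}$ follow $\p B_{r_l}$ anticlockwise until it first meets the free surface, and call this arc $J_l$. Traversing $J_{l-1}$ backwards, then $I_l$, then $J_l$, we obtain a cross-cut $\Gamma_l$ of the fluid domain. It separates a bounded Jordan domain from a component adjacent to the whole bed. The components to the left of $\Gamma_1$ and $\Gamma_2$ are disjoint: they are the two pieces into which $J_1$ divides the component to the left of the cross-cut formed by $J_0,I_1,I_2,J_2$. Hence one of them is bounded. Let $\mathcal A_+$ be its area in the original variables. By Lemma \ref{form}, the integral of $\omega$ over any arc of the free surface has modulus at most $4\si$, and Stokes' theorem gives
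$$-\tfrac14a^2e^{-i\beta}\log R=-2g\mathcal A_++O(1).$$
Following the circles clockwise instead, we find a bounded component on the right of its cross-cut, with area $\mathcal A_-$, and
$$-\tfrac14a^2e^{-i\beta}\log R=2g\mathcal A_-+O(1).$$
As $\mathcal A_\pm\ge0$, both areas are $O(1)$. Thus $a^2\log R=O(1)$, which is false for large $R$.
\end{proof}

\subsection{The conformal mapping}

We next show that the water cannot form a thin neck.

\begin{lem}\label{disc}
Every point of $\cS$ lies on the boundary of a disc of radius $c/\La$ contained in $\Omega$.
\end{lem}

\begin{proof}
Let $p(s)$ parameterise $\cS$ by arclength. The function
$$(s,s')\mapsto\frac{2\,(p(s')-p(s))\cdot\nu(s)}{|p(s')-p(s)|^2}$$
extends continuously to the diagonal, with value $-\kappa$, and tends to $0$ as $|s-s'|\to\infty$. It is at most $1/\rho$ exactly when $|p(s)+\rho\nu(s)-p(s')|\ge\rho$. Since $\cS$ is at distance at least $c$ from the bed, it suffices to bound this function by $C\La$. Suppose that its maximum is $1/\rho$, where $\rho=\eps/\La$ and $\eps>0$ is small. By Proposition \ref{curv} it is attained at some $(s_1,s_2)$ with $s_1\ne s_2$. Write $p_l=p(s_l)$ and $\kappa_l=\kappa(s_l)$.

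The curve $o(s)=p(s)+\rho\nu(s)$ stays at distance at least $\rho$ from $\cS$. The disc $B_\rho(o(s_1))$ lies in $\Omega$ and touches $\cS$ at $p_1$ and $p_2$. As $o'=(1+\rho\kappa)p'\ne0$ and $|o(s)-p_2|$ is least at $s_1$, the points $p_1,p_2$ are antipodal. Take Cartesian coordinates $(\xi_1,\xi_2)$ in which they are $(0,\rho)$ and $(0,-\rho)$. The arcs of $\cS$ through them are graphs $\xi_2=f_1(\xi_1)$ and $\xi_2=-f_2(\xi_1)$, with $f_l''(0)=\kappa_l$. Near $s_1$, the curve $o$ is a graph $\xi_2=f_0(\xi_1)$ with $f_0''(0)=\kappa_1/(1+\rho\kappa_1)\le\kappa_1$. Since $f_0+f_2\ge\rho$, with equality at $0$, we obtain $\kappa_1+\kappa_2\ge0$. Therefore
\begin{equation}\label{neck}
q(p_1)^2+q(p_2)^2\ge b(p_1)+b(p_2)=2b(o(s_1))\ge2(Q-2gH)+4g\rho\ge c\La\eps .
\end{equation}
Here we used that $o(s_1)$ has height at most $H-\rho$. The last inequality comes from the first term when $\La$ is large, and from the second otherwise.

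Let $L=\eps^{-1/4}\rho$. By the curvature bound, the graphs extend over $|\xi_1|\le L$, with $|f_l-\rho|\le C\eps^{1/2}\rho\le\rho/2$. In the part of $\Omega$ between them, $|\psi|\le C\rho^{1/2}$ by \eqref{psibd} and Proposition \ref{curv}. On the boundary of this set $\psi$ vanishes, except where $|\xi_1|=L$. The maximum principle gives there
$$|\psi|\le\frac{|\gamma|}2(4\rho^2-\xi_2^2)+C\rho^{1/2}\cos\frac{\xi_2}{2\rho}\,\frac{\cosh(\xi_1/2\rho)}{\cosh(L/2\rho)} .$$
Lemma \ref{barrier}, with $r=\rho$, now yields $q(p_l)\le C\rho+C\rho^{-1/2}\exp(-\eps^{-1/4}/2)\le C\La^{1/2}\eps$. Together with \eqref{neck}, this gives $\eps\ge c$.
\end{proof}

\begin{thm}\label{apriori}
Every $(m,w)$ in the closure $\overline\cP$ satisfies
$$c\le\cW\le C,\qquad -h+c\le w\le C,\qquad|\kappa|\le C(1+m^2),\qquad 1+Q\asymp1+m^2 .$$
Every element of $\overline\cP\setminus\cP$ is a touching wave. Closed subsets of $\overline\cP$ on which $m$ is bounded are compact, and this remains true if $\gamma$ varies in a compact interval.
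\end{thm}

\begin{proof}
It is enough to prove the inequalities on $\cP$, where only the first is still to be shown. Put $\mu=|\nabla y|=\cW^{-1/2}$ on $\cS$. Lemmas \ref{koebe} and \ref{barrier}, with $r\asymp1/\La$, give $\mu+|\nabla\chi|\le C\La^{1/2}$ on $\cS$. By \eqref{split} and Proposition \ref{curv}, also $|m|\mu\le C\La^{1/2}$. Hence $\mu\le C$.

For the lower bound, take $\rho=c/\La$ with $c$ small. By Lemma \ref{disc}, the map $(s,r)\mapsto p(s)+r\nu(s)$, $0<r<\rho$, is injective into $\Omega$, with Jacobian at least $1/2$. So $\cS_0$ has length at most $2\mathcal A/\rho\le C\La$. In this collar $-y$ is positive and harmonic, and it vanishes on $\cS$. After dilation by $\La$ the curvature is bounded, and the boundary Harnack principle gives
\begin{equation}\label{harnack}
\mu(s)\le C\mu(s')\qquad\text{for }|s-s'|\le1/\La .
\end{equation}
Since $\int_{\cS_0}\mu\,\dd s=2\pi$, this bounds $\mu$ from below as long as $\La$ is bounded.

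Suppose now that $\La\to\infty$ and $\min\mu\to0$ along a sequence. Fix $R>1$, and let $J$ be an arc of length $R/\La$ starting at a minimum point of $\mu$. By \eqref{harnack}, $\max_J\mu\to0$. Green's formula with a cut-off $\phi$ at scale $R/\La$, equal to $1$ on $J$, gives
$$\int_J|\nabla\chi|\,\dd s\le\int_\Omega(\chi\Delta\phi+\phi)\le C(R/\La)^{1/2}.$$
Hence $\int_Jq^2\dd s\le C\La^{1/2}\int_Jq\,\dd s\le CR^{1/2}+o(1)$. Subdividing $J$ and letting $R\to\infty$ slowly, we find arcs of length $12\pi\si/\La$ on which $\int q^2\dd s\to0$. Now $2\si\,\dd\theta/\dd s=q^2-b$, and $b/\La\to1$ uniformly. After a rigid motion and dilation by $\La$, these arcs therefore converge in $C^1$ to a circle of radius $2\si$ described three times clockwise. Two successive turns cross a ray from the centre at distinct points whose distance tends to zero, and $\nu$ at these points tends to the inward radial direction. The inner point then lies in the disc that Lemma \ref{disc} attaches to the outer one. This is impossible, so $\mu\ge c$.

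If $m$ is bounded, so are $\tau$ and $\theta'=\kappa e^\tau$. Then $\tau'=\cC\theta'$ is bounded in every $L^p$, $p<\infty$, so $z'$ is bounded in $C^{0,\al'}$ for every $\al'<1$. By \eqref{Pdef} and \eqref{bern}, the same is true of $P$, $\theta'$ and $\tau'$ in turn. Thus $w$ is bounded in $C^{2,\al'}$, and taking $\al'>\al$ gives compactness. Finally, for a limit of physical solutions, $z$ is injective on $\cR$ by Hurwitz's theorem, and $|z'|\ge c$ on $\overline\cR$ by the minimum principle. So only the last condition in \eqref{phys} can fail.
\end{proof}

\subsection{The inflection points of fast waves}

There is no bound for $m$ on the set of all non-laminar solutions, since short waves travel fast. To bound it along a branch we use the following nodal property.

\begin{thm}\label{nodal}
There exists $\bar m>0$ such that, if $(m,w)\in\overline\cP$, $w\not\equiv0$ and $|m|\ge\bar m$, then all zeros of $\kappa$ are simple. Their number $Z(m,w)$ in one period is locally constant on this set of solutions, and $Z(m,w)\to\infty$ as $|m|\to\infty$, uniformly in $w$.
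\end{thm}

\begin{proof}
We work on the real axis, with $|m|$ large, and $\|\cdot\|_p$ is the $L^p$ norm over a period. By \eqref{kernel},
$$P=\la+\gamma\Big(\frac{[w^2]}{2h}-w-\frac12\int_{-\pi}^\pi K(r)\big(w(t)-w(t-r)\big)^2\dd r\Big).$$
Since $|w'|\le C$, it follows that
\begin{equation}\label{Pest}
|P-\la|\le C,\qquad|P'(t)|\le C|w'(t)|+C\int_{-\pi}^\pi\frac{|w'(t)-w'(t-r)|}{|r|}\,\dd r .
\end{equation}
In particular $P^2\asymp b\asymp\La$, and we may write \eqref{bern} as
\begin{equation}\label{sinh}
\theta'=-B\sinh u,\qquad B=\frac{|P|b^{1/2}}\si,\qquad u=\tau-\tau_0,\qquad\tau_0=\log\frac{|P|}{b^{1/2}} .
\end{equation}
Here $B\asymp\La$ and $|u|\le C$, and $u$ has the same zeros as $\kappa$. Put
$$N=\|w'\|_2+\|u\|_2>0,\qquad\delta=|\tau_0'|+|B'|/B,\qquad\eta=\La^{-1/2}\log\La .$$

From \eqref{sinh} and $\tau'=\cC\theta'$ we get $\|F'\|_2+\|w''\|_2\le C\La N$. Hence $\|w'\|_\infty\le C\La^{1/2}N$, and
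$$\|w'-w'(\cdot-r)\|_2\le CN\min\{1,\La|r|\},\qquad\|w'-w'(\cdot-r)\|_\infty\le C\La^{1/2}N\min\{1,\La|r|\}^{1/2}.$$
As $\delta\le C\La^{-1/2}(|P'|+|w'|)$, we deduce from \eqref{Pest} that
\begin{equation}\label{delta}
\|\delta\|_2\le C\eta N,\qquad\|\delta\|_\infty\le C\eta\La^{1/2}N .
\end{equation}
By \eqref{conj}, $\|\theta\|_2\le\|\tau-[\tau]\|_2\le\|u\|_2+C\eta N$. Also $|w'|=e^\tau|\sin\theta|\le C|\theta|$ and $\|u'\|_2\le C\La N$. For large $\La$ we conclude that
\begin{equation}\label{norms}
\|u\|_2\asymp N,\qquad\|\theta\|_2\le CN,\qquad\|u\|_\infty\le C\La^{1/2}N .
\end{equation}

Let $E=B(\cosh u-1)\asymp\La u^2$. By \eqref{sinh},
\begin{equation}\label{square}
\imag(F'^2)=2\tau'\theta'=-2E'+f,\qquad f=2B'(\cosh u-1)-2B\tau_0'\sinh u,
\end{equation}
and $|f|\le C\La\delta|u|$. On $y=-h$ the function $F'^2$ is real and non-negative, so \eqref{conj} gives
$$\tau'^2-\theta'^2\ge-2\cC E'+\cC f .$$
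Suppose that $u(t_0)=0$. Then $\theta'$, $E$ and $f$ vanish at $t_0$. Put $I^2=\int_{-\pi}^\pi u(t_0-r)^2r^{-2}\dd r$, so that $I\ge cN$. By \eqref{kernel}, the Cauchy--Schwarz inequality and \eqref{delta},
$$\tau'(t_0)^2\ge c\La I^2-C\La I\|\delta\|_2\ge c\La N^2$$
for large $\La$. Since $\tau_0'(t_0)^2\le C\eta^2\La N^2$, we have $u'(t_0)\ne0$. So the zeros are simple. Their number is locally constant because $u\in C^1$ depends continuously on $(m,w)$.

Suppose finally that $Z$ stays bounded along a sequence with $|m|\to\infty$. Along a subsequence, some fixed interval contains no zero of $\theta'$. Let $\phi\ge0$, $\phi\not\equiv0$, be smooth and supported in it. As $E\le|u||\theta'|$, integration by parts and \eqref{norms} give
\begin{equation}\label{small}
[E\phi]\le\|u\|_\infty\big|[\theta'\phi]\big|=O(\La^{1/2}N^2)=o([E]),
\end{equation}
because $[E]\asymp\La N^2$. On the other hand, $|F'|\le C\|\theta\|_2\le CN$ on $y=-h$. Moving the contour to this line shows that each fixed Fourier coefficient of $F'^2$ is $O(N^2)$. Since $\|f\|_1\le C\eta\La N^2$, it follows from \eqref{square} that each Fourier coefficient of $E$ other than the mean is $o([E])$. The non-negative functions $E/[E]$ therefore tend weakly to $1$ as measures, which contradicts \eqref{small}.
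\end{proof}

\section{Global bifurcation}

Let $\cX_n$ be the space of even, $2\pi/n$-periodic functions in $C^{2,\al}_{2\pi,0}$. For $n\in\mathbb N$ let $\la_-(n)<0<\la_+(n)$ be the roots of
\begin{equation}\label{disp}
\si n^2+g-\gamma\la-\la^2n\coth(nh)=0,
\end{equation}
and call $m_\pm(n)=h\la_\pm(n)+\gamma h^2/2$ the critical values. In \cite{dB}, equation \eqref{dBeq} is written as $\mathcal F(m,w)=0$, where $\mathcal F$ is real-analytic on the subset $\{\cW>0\}$ of $\R\times\cX_1$. The laminar flows $(m,0)$ are solutions, and $\p_w\mathcal F(m,0)$ is invertible unless $m$ is critical. We consider $m^*$ and $n$ such that, for one choice of sign,
\begin{equation}\label{simple}
m^*=m_\pm(n),\qquad m^*\ne m_\pm(jn)\quad\text{for all }j\ge2 .
\end{equation}
Every critical value admits such an $n$. The following is \cite[Theorem 3.3]{dB}, applied with wavenumber $n$.

\begin{thm}[de Boeck]\label{dBthm}
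Assume \eqref{simple}. There is a continuous curve $\mathscr C_{m^*}=\{(m_s,w_s):s\in\R\}\subset\R\times\cX_n$ of solutions of \eqref{dBeq}, with a real-analytic reparameterisation near each point, such that $(m_0,w_0)=(m^*,0)$ and $w_s=s\cos nt+o(s)$. Small $s\ne0$ give all the non-laminar solutions near $(m^*,0)$ in $\R\times\cX_n$, and also in $\R\times\cX_1$ if $m^*$ is critical for only one integer. Either $|m_s|+\|w_s\|_{C^{2,\al}}+1/\min\cW\to\infty$ as $s\to\pm\infty$, or the curve is a closed loop, that is, periodic in $s$.

Moreover, in the closure of the set of non-laminar solutions in $\R\times\cX_n$, the connected component of $(m^*,0)$ is unbounded, or has $\inf\cW=0$, or contains a second laminar flow.
\end{thm}

The curve is the one produced by analytic global bifurcation theory, and we need one further property of that construction \cite[Theorem 9.1.1]{BT}. Suppose that $m_s$ is not constant near $s=0$, and that two distinct positive parameter values give the same point, at which $\p_w\mathcal F$ is invertible. Then the curve is a closed loop, and the two values differ by a multiple of its least period.

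Let $\Sigma_n$ be the closure of the set of non-laminar \emph{physical} solutions in $\R\times\cX_n$. Given \eqref{simple}, let $\cK_{m^*}$ be the connected component of $(m^*,0)$ in $\Sigma_n$. We can now state the main result.

\begin{thm}\label{main}
Let $g,\si,h,k>0$ and $\gamma\in\R$, and let $m^*$ and $n$ satisfy \eqref{simple}.
\begin{enumerate}[(i)]
\item Every connected component of $\Sigma_1$ is compact, and consists of physical solutions and touching waves. The same is true of $\cK_{m^*}$.
\item Exactly one of the following occurs:
\begin{enumerate}[(A)]
\item there exist finite $s_-<0<s_+$ such that $(m_s,w_s)$ is physical for $s_-<s<s_+$ and is a touching wave for $s=s_\pm$;
\item $\mathscr C_{m^*}$ is a closed loop of physical solutions.
\end{enumerate}
\item For all sufficiently large $n$, alternative (A) holds, and each non-laminar wave with $s_-\le s\le s_+$ has exactly $2n$ inflection points in $0\le t<2\pi$.
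\item Either $\cK_{m^*}$ contains a touching wave, or it contains both $(m_+(n'),0)$ and $(m_-(n'),0)$ for some $n'$, together with a non-laminar wave that has a stagnation point on its surface. There exists $\gamma_0=\gamma_0(g,\si,h,k)>0$ such that, if $|\gamma|\le\gamma_0$, then every $\cK_{m^*}$ contains a touching wave.
\end{enumerate}
Furthermore, there exist $g,\si,h,k>0$ for which (B) holds with $\gamma=0$ and $m^*=m_+(1)$.
\end{thm}

\begin{rem}
Part (i) applies also to secondary branches and to components which contain no laminar flow. In case (A), the physical waves with $s$ close to $s_\pm$ overhang. Part (iii) concerns the short-wave regime, in which perturbations of Crapper's waves were constructed in \cite{dB2}. In the other parts, $g$, $\si$, $h$, $k$ and $n$ are unrestricted.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part (i).} The laminar flows in $\Sigma_1$ have critical values of $m$. Since $\la_\pm(n)=\pm(\si n)^{1/2}+O(1/n)$, we may enlarge $\bar m$ so that each critical value with $|m|\ge\bar m$ belongs to only one integer $n$, and has the sign of the corresponding $\la_\pm(n)$. Near such a laminar flow, $\Sigma_1$ is the local curve of Theorem \ref{dBthm}. The function $u$ in \eqref{sinh} depends smoothly on $(m,w)$, with values in $C^1$, and vanishes when $w=0$. So $u/s$ converges in $C^1$ as $s\to0$, and by \eqref{sinh} the limit is a positive multiple of $\cos nt$. Thus $Z=2n$ for small $s\ne0$. Setting $Z=2n$ at the laminar flow makes $Z$ locally constant on all of $\Sigma_1\cap\{|m|\ge\bar m\}$.

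By Theorem \ref{apriori}, the set $\Sigma_1\cap\{|m|=\bar m\}$ is compact, so $Z\le Z_0$ on it for some $Z_0$. For each $j\ge Z_0$, the set
$$\{(m,w)\in\Sigma_1:|m|\le\bar m\}\cup\{(m,w)\in\Sigma_1:|m|\ge\bar m,\ Z\le j\}$$
is then open and closed in $\Sigma_1$. It is compact by Theorems \ref{apriori} and \ref{nodal}. These sets cover $\Sigma_1$, so every component lies in one of them. The description of its elements is contained in Theorem \ref{apriori}, and $\cK_{m^*}$ is a closed connected subset of $\Sigma_1$.

\emph{Part (ii).} Let $(s_-,s_+)$ be the largest interval containing $0$ on which the curve is physical. By analyticity, $w_s$ does not vanish identically on any interval of $s$. This part of the curve therefore lies in the compact set $\cK_{m^*}$, on which $\cW\ge c$. If either endpoint is infinite, Theorem \ref{dBthm} shows that the curve is periodic, and (B) holds. Otherwise both endpoints give elements of $\overline\cP\setminus\cP$, and (A) holds.

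\emph{Part (iii).} Let $|m^*|>\bar m$ and $2n>Z_0$. By the proof of (i), on $\cK_{m^*}$ we have $|m|>\bar m$ and $Z=2n$, and the only laminar flow in $\cK_{m^*}$ is $(m^*,0)$.

We first check that, for large $n$, the local curve has a non-zero quadratic term in $m$. Rescaling lengths by $n$ and velocities by $n^{-1/2}$ turns it into the first-mode curve for depth $nh$, vorticity $\gamma n^{-3/2}$, gravity $gn^{-2}$ and surface tension $\si$. For a first-mode curve, expansion of \eqref{bern} to third order gives the quadratic coefficient of $\la$ as a rational function of $\la_\pm(1)$, $\gamma$, $g$, $1/h$ and $\coth(jh)$, $j\le3$. Its only denominators are the left side of \eqref{disp} at frequency $2$, and the $\la$-derivative of that expression at frequency $1$. For the rescaled parameters these tend to $2\si$ and $\mp2\si^{1/2}$. The coefficient therefore tends to its value for Crapper's waves \cite{Cr}, which is non-zero since for them $\la^2=\si(1-s^2/8+O(s^4))$. So $\dd m_s/\dd s\ne0$ for small $s\ne0$, and by Lyapunov--Schmidt reduction $\p_w\mathcal F$ is invertible at these points.

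Suppose that (B) holds, and let $T_1>0$ be the time of first return to $(m^*,0)$. For $0<s<T_1$ the curvature is even in $t$ and has only simple zeros, so $\kappa(0)\ne0$. By continuity from small $s>0$, it is negative. On the local curve, $\kappa(0)<0$ only on the half with positive parameter. Hence, as $s\uparrow T_1$, we have $(m_s,w_s)=(m_{s'},w_{s'})$ with $s'>0$ and $s'\to0$. The numbers $s-s'$ are multiples of the least period, yet they tend to $T_1$ and are smaller than $T_1$. This is impossible.

\emph{Part (iv).} Suppose that $\cK=\cK_{m^*}$ contains no touching wave. By the proof of (i), $\cK$ is a component of a compact, relatively open subset of $\Sigma_n$. In a compact metric space, a component is the intersection of the open and closed sets containing it. So $\cK$ lies in a compact, relatively open set $\cK'\subset\Sigma_n$ of physical solutions. As \eqref{phys} is an open condition, $\cK'$ is also open and closed in the closure of the set of all non-laminar solutions in $\R\times\cX_n$.

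Being compact, $\cK$ contains finitely many laminar flows. Let $n'$ be the largest multiple of $n$ for which it contains one of $(m_\pm(n'),0)$. By maximality, \eqref{simple} holds for this point and $n'$. The corresponding component in $\R\times\cX_{n'}$ from Theorem \ref{dBthm} is connected, so it lies in $\cK'$ and hence in $\cK$. It must therefore contain a second laminar flow, which is critical for a multiple of $n'$. By maximality again, this is the other one of $(m_\pm(n'),0)$.

The continuous function $P$ on the connected set $\cK\times\R$ now takes the values $\la_-(n')<0$ and $\la_+(n')>0$, so it has a zero. This zero does not occur at a laminar flow, because $\la\ne0$ at every critical value. The first assertion follows.

If $|\gamma|$ is small, the left side of \eqref{disp} is positive at $\la=-\gamma h/2$ for every $n$, so that $m_-(n)<0<m_+(n)$. It remains to show that $\Sigma_1$ then has no point with $m=0$. Otherwise there are $\gamma_j\to0$ and corresponding points $(0,w_j)\in\Sigma_1$. By Theorem \ref{apriori}, a subsequence converges to a solution with $\gamma=m=0$. For this solution $2\si\kappa=-b\le0$ and $\int_{\cS_0}\kappa\,\dd s=0$, so $w=0$. But by the implicit function theorem, all solutions near $(\gamma,m,w)=(0,0,0)$ are laminar. This contradicts the definition of $\Sigma_1$.

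\emph{A closed loop.} Take $\gamma=0$, $g=k=1$ and $h$ small. Define $c_h$ and $\beta_h$ by requiring that $1+\beta_hn^2h^2-c_hnh\coth(nh)$ vanish for $n=1$ and $n=4$. The function
$$x\coth x=1+\sum_{j\ge1}\frac{2x^2}{x^2+j^2\pi^2}=1+\frac{x^2}3-\frac{x^4}{45}+\dots$$
is strictly concave in $x^2$, so the expression vanishes for no other $n\in\mathbb N$. As $h\to0$ we have $c_h\to1$ and $\beta_h\to1/3$, and for fixed $n$ the expression equals $\frac1{45}h^4(n^2-1)(n^2-16)(1+o(1))$. With $\la>0$, put
$$\la^2=hc_h+\frac{h^5}{45}\mu,\qquad\si=h^2\beta_h+\frac{h^4}{45}\eps,\qquad w=\frac{2h^5}{135}v .$$
Subtract from \eqref{bern} its mean and divide by $4h^9/(45\cdot135)$. As $h\to0$, each Taylor coefficient of the resulting equation, evaluated on fixed trigonometric polynomials, tends to that of
\begin{equation}\label{model}
(\p_t^2+1)(\p_t^2+16)v-\mu v-\eps v''+v^2-[v^2]=0 .
\end{equation}

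For fixed $h$, make the Lyapunov--Schmidt reduction at $(v,\mu,\eps)=0$, and let $A_1,A_4$ be the coefficients of $\cos t$ and $\cos4t$ in $v$. The shift $t\mapsto t+\pi$ shows that the first reduced equation is odd in $A_1$ and the second is even. Products of fewer than four factors of frequency $1$ do not contain frequency $4$. The reduced equations are therefore
$$A_1p_1=0,\qquad A_4p_4+A_1^4r=0,$$
where $p_1,p_4,r$ are analytic in $(A_1,A_4,\mu,\eps)$ and even in $A_1$. Neither equation has terms quadratic in $(A_1,A_4)$, since these have frequencies $0,2,3,5,8$. Each Taylor coefficient involves finitely many frequencies, and so converges as $h\to0$ to the one computed from \eqref{model}.

For \eqref{model}, the symbol at frequencies $2,3,5,8$ is $-36,-56,216,3024$. The quadratic part of $v$ is thus
$$\frac{A_1^2}{72}\cos2t+\frac{A_1A_4}{56}\cos3t-\frac{A_1A_4}{216}\cos5t-\frac{A_4^2}{6048}\cos8t,$$
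and its cubic part when $A_4=0$ is $\frac1{4032}A_1^3\cos3t$. This gives
\begin{gather*}
p_1=-\mu+\eps+\frac{A_1^2}{72}+\frac{5A_4^2}{378}+\dots,\qquad
p_4=-\mu+16\eps+\frac{5A_1^2}{378}-\frac{A_4^2}{6048}+\dots,\\
r(0)=\frac1{10368}+\frac1{4032}.
\end{gather*}
Fix a small $h$, solve $p_1=0$ for $\mu$, and substitute in the second equation. Then $r(0)>0$ and
$$p_4=a_0\eps-a_1A_1^2-a_4A_4^2+O\big((|A_1|+|A_4|+|\eps|^{1/2})^3\big),$$
where $(a_0,a_1,a_4)$ is close to $(15,\frac1{1512},\frac3{224})$. Choose a small closed disc $U$ about the origin of the $(A_1,A_4)$-plane, and then a small $\eps>0$, so that $r>0$ on $U$, $p_4<0$ on $\p U$, and $p_4>0$ at the origin. The compact set
$$\Gamma=\{(A_1,A_4)\in U:A_4p_4+A_1^4r=0,\ A_4\le0\}$$
does not meet $\p U$. It meets $A_4=0$ only at the origin, and near the origin all zeros of $A_4p_4+A_1^4r$ have $A_4\le0$. So $\Gamma$ is relatively open in the zero set of this function.

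The origin corresponds to the laminar flow with $m^*=m_+(1)$. This value is critical only for $n=1$, because $p_4\ne0$ there. The curve $\mathscr C_{m^*}$ leaves it with $A_1\ne0$, and hence with $p_1=0$. By analyticity, $p_1$ vanishes along the curve for as long as the reduction is valid. Since $\Gamma$ is compact and relatively open, the curve never leaves the set of solutions corresponding to $\Gamma$. These are all small, and so physical. By (ii), alternative (B) holds.
\end{proof}

\begin{rem}
In the last example the continuum $\cK_{m^*}$ contains a touching wave, by (iv), although the curve $\mathscr C_{m^*}$ does not. For curves, the dichotomy in (ii) therefore cannot be shortened. For continua one question remains. When the vorticity is strong, we have not excluded the possibility that some $\cK_{m^*}$ joins $m_+(n')$ to $m_-(n')$ without containing a touching wave. By (iii), this can happen for at most finitely many critical values.
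\end{rem}

\end{document}
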